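\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Gg}{\mathcal G}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[KPZ fixed point from a reversible cellular automaton]{The KPZ fixed point as the scaling limit of a reversible cellular automaton}
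\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a reversible cellular automaton on $\Z$, with a finite alphabet and an explicit local rule, whose height function converges in finite-dimensional distributions to the stationary Kardar-Parisi-Zhang (KPZ) fixed point. The dynamics is deterministic and the initial state is i.i.d.\ uniform. In particular, the height has Baik-Rains fluctuations, its variance is asymptotic to an explicit multiple of $t^{2/3}$, and the two-point function of the conserved charge converges to the Pr\"ahofer-Spohn function. To our knowledge, this is the first derivation of the KPZ fixed point from a deterministic one-dimensional system with finitely many states per site. The automaton is an exclusion process that reuses its own bits, after mixing them by an expander. We show that the resulting memory disappears in the limit, because information leaves the interface near its minima and can reach large scales again only near its maxima. The estimate behind this statement comes from the two-type invariant measure and from exit point bounds.
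\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Growth with and without noise}
The Kardar-Parisi-Zhang (KPZ) class \cite{KPZ} is expected to contain almost every one-dimensional system with a local conservation law and a curved flux. Its limit objects are the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. Convergence to them is known for solvable last-passage models \cite{DV}, for the asymmetric simple exclusion process and the stochastic six-vertex model \cite{ACH}, and for certain perturbations of solvable models \cite{QS,DZ}. All of these models use new randomness at every point of space-time.

The physical prediction does not ask for such a supply. According to van Beijeren \cite{vB} and Spohn \cite{Spohn}, KPZ statistics should appear in deterministic, reversible systems in equilibrium, where only the initial state is random. One can of course store an infinite supply of noise in the digits of a real variable, or along a second space direction. For a cellular automaton on $\Z$ with a finite alphabet this is impossible. Its history in a space-time box of side $n$ is determined by $O(n)$ bits, whereas an exclusion process uses order $n^2$ bits in the same box. Such automata are therefore a strict test of whether the KPZ class extends to deterministic dynamics.

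\subsection{Deterministic systems and the KPZ class}
The numerical evidence is strong. Kim, H\"ubner, Garrahan and Doyon \cite{KHGD} observed the scaling function of Pr\"ahofer and Spohn \cite{PS} in deterministic circuits with three states per site. Sharipov, Koterle, Grozdanov and Prosen \cite{SKGP} found the dynamical exponent $3/2$ in several reversible automata, sometimes with other scaling functions. For chaotic quantum circuits see \cite{SDKH}.

The exponent $3/2$ also occurs in integrable isotropic spin chains \cite{LZP,KP}, and proofs of transport exponents for such chains have recently been announced (see \cite{XXZ} and its references). The fluctuations there appear to differ from those of the KPZ fixed point \cite{Ros}, and the identification of the two-point function remains unproved \cite{KUD}. We know of no theorem that derives the KPZ fixed point, or its one-point law, from a deterministic chain with finitely many states per site.

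\subsection{Multi-type invariant measures}
Busani, Sepp\"al\"ainen and Sorensen \cite{BSS} showed that convergence to the directed landscape, together with exit point bounds, forces the multi-type invariant measures of a model to converge to the stationary horizon. Membership of the KPZ class is an input to their theorem. Here the same objects are used in the opposite direction. From exit point bounds and the two-type invariant measure of one solvable model, we deduce that its scaling limit survives a perturbation that is strong enough to remove the noise altogether.

\subsection{Our contributions}\label{sec:contrib}
We first describe the automaton. There are \emph{spins} $s_i\in\{0,1,2\}$ for $i\in\Z$. To \emph{flip} a spin is to exchange the values $0$ and $1$. A \emph{collision} at $x\in\Z$ is the map
\[
(s_{x-1},s_x)\mapsto(s_x,s_{x-1}),\qquad\text{except that}\qquad (1,1)\leftrightarrow(2,2).
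\]
Cell $j\in\Z$ consists of the spins $s_{2j-1},s_{2j}$ and a \emph{register} $(b_j,c_j)\in\F_2^3\times\F_2^3$. For $a\in\{0,1,2,3\}$, let $\Gamma_j^a$ be the following permutation of the states of cells $j-1$ and $j$.
\begin{enumerate}[label=(\roman*)]
\item Replace $(b_j,c_j)$ by $(b_j,c_j)$, $(c_j,b_j)$, $(b_j+c_j,c_j)$ or $(b_j+c_{j-1},c_j)$, for $a=0,1,2,3$ respectively. Let $\beta_1,\dots,\beta_6$ be the bits of the new register.
\item Flip $s_{2j-1}$ if $\beta_1=1$ and $s_{2j}$ if $\beta_2=1$. Collide at $2j$. Flip $s_{2j-1}$ if $\beta_3=1$ and $s_{2j}$ if $\beta_4=1$.
\item Collide at $2j-1$. Flip $s_{2j-2}$ if $\beta_5=1$ and $s_{2j-1}$ if $\beta_6=1$.
\end{enumerate}
Every second cell carries a \emph{token}. At time $n$, the token $a_k\in\{0,1,2,3\}$ is at cell $j=n-2k$. Between times $n$ and $n+1$ it applies $\Gamma_j^{a_k}$ and moves one cell to the right. If two cells and their token are read as one letter, then two time steps form a translation-invariant cellular automaton with a finite alphabet, and so does the inverse map. We start with all spins, registers and tokens independent and uniform. This law is invariant.

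The height function $H(x,n)$ is defined at time zero by $H(0,0)=0$ and
\begin{equation}\label{eq:height}
H(i+1,0)-H(i,0)=\sigma_i\bigl(2\cdot\ind\{s_i=2\}-1\bigr),
\end{equation}
where $\sigma_i=1$ for $i\in4\Z$ and $\sigma_i=-1$ otherwise. Afterwards, $H(x,\cdot)$ decreases by $2$ at each collision at $x$ whose incoming pair is $(0,0)$, $(0,1)$ or $(1,0)$. The gradient of $H$ is a locally conserved charge.

Let $\Ll$ be the directed landscape and $B$ an independent two-sided Brownian motion with $\Var B(x)=2|x|$. The stationary KPZ fixed point is
\[
\hh(x,0)=B(x),\qquad \hh(x,t)=\sup_{z\in\R}\{B(z)+\Ll(z,0;x,t)\}\quad(t>0).
\]
The law of $\hh(0,1)$ is the Baik-Rains distribution \cite{BR}. With $\mathsf g(x)=\Var\hh(x,1)$, the Pr\"ahofer-Spohn function is $f_{\rm KPZ}=\mathsf g''/4$.

\begin{theorem}\label{thm:main}
As $N\to\infty$, the field
\[
H^N(x,t)=\frac{3H(\lfloor xN^2\rfloor,\lfloor tN^3\rfloor)+tN^3-xN^2/2}{2N},\qquad x\in\R,\ t\ge0,
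\]
converges to $\hh$ in finite-dimensional distributions. The mean and variance of $H^N(x,t)$ converge to those of $\hh(x,t)$. In particular, $\Var H(0,n)\sim\frac49\mathsf g(0)n^{2/3}$.

Let $\varrho(x,n)=H(x+4,n)-H(x,n)$. For every $\varphi\in C_c^\infty(\R)$, as $n\to\infty$ through even integers,
\begin{equation}\label{eq:twopoint}
\sum_{x\in4\Z}\varphi(xn^{-2/3})\Cov\bigl(\varrho(x,n),\varrho(0,0)\bigr)\longrightarrow\frac{32}{9}\int_\R\varphi(x)f_{\rm KPZ}(x)\,dx .
\end{equation}
\end{theorem}

The rule is fixed, and no parameter is tuned with $N$. It has been designed for the proof: the tokens stream freely, and the spins do not act on the registers. The case of a generic conservative rule, such as those simulated in \cite{KHGD}, remains open.

Theorem \ref{thm:main} follows from a general criterion, Theorem \ref{thm:compare}, which permits any local way of mixing the registers that has a spectral gap. The argument has three parts.

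\smallskip
(1) If time is counted in tokens, the system is a Markov chain that receives two random bits per step for the whole line. If the registers were resampled at each step, the heights would perform a totally asymmetric simple exclusion process (TASEP). They are instead mixed by the four maps in (i), which form an expander of Margulis type \cite{Mar}.

\smallskip
(2) We expand in the number of steps at which the registers remember something about the spins. An energy identity shows that the series converges geometrically, uniformly in time. The same phenomenon underlies the theorem of Golowich and Vadhan \cite{GV} that expander walks fool permutation branching programs. It bounds the distance from TASEP by a constant, but it does not make that distance small.

\smallskip
(3) We show that each correction in the series vanishes on the KPZ scale. A local change of the height $h$ affects the distant future only near an exit point, where $h$ looks like a maximum. By time reversal, it is correlated with the distant past only where $h$ looks like a minimum. A memory effect requires both at one place. The two-type invariant measure reduces this coincidence to a non-intersection event for independent random walks, whose probability is small enough.

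\smallskip
Comparing a model with TASEP through Dirichlet forms is the approach of Quastel and Sarkar \cite{QS}. Localizing a replacement error near the maximizers of a variational problem is central to \cite{DZ}. The reduction to independent walks on the two sides of a point is due to Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. Our exit point bound follows the method of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, as presented in \cite[Section 4]{BSS}.

\subsection{Notation and conventions}
\begin{enumerate}
\item A \emph{path} is a function $h:\Z\to\Z$ with increments $\pm1$. Edge $i$ is the pair $(i,i+1)$. A \emph{run} is a string of consecutive equal increments. The wedge at $z$ is the path $\mathsf w_z(x)=-|x-z|$.
\item If $x$ is a local minimum or maximum of $h$, then $h^x$ is the other path that agrees with $h$ off $x$. Otherwise $h^x=h$. We put $\nabla_xw(h)=w(h^x)-w(h)$.
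\item The path $h^{a,b}$ has the increments of $h$ on edges $a$ and $b$ exchanged, and agrees with $h$ outside the interval between them.
\item A point $x$ is an \emph{$R$-maximizer} of $F$ if $F(x)\ge\max F-R$.
\item The constants $c,C\in(0,\infty)$ may change from line to line. Constants in exponents of the form $R^C$ or $T^{C\delta}$ are absolute. A quantity is \emph{negligible} if it is $O(T^{-p})$ for every $p$.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:general} states the comparison theorem and derives it from two propositions. Section \ref{sec:automaton} checks its hypotheses for the automaton. Section \ref{sec:details} proves the two propositions. Three estimates for random walks are collected in the appendix.

\section{The models and a general comparison theorem}\label{sec:general}

\subsection{TASEP with sublattice updates}
Let $\omega_{x,n}$ be i.i.d.\ Bernoulli$(3/4)$ variables. Define $h_{n+1}=\Phi_nh_n$ by
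\[
\Phi_nh(x)=\max\{h(x-1)-1,\ h(x+1)-1,\ h(x)-2\omega_{x,n}\}\qquad\text{for }x\equiv n\ (\mathrm{mod}\ 2),
\]
and $\Phi_nh(x)=h(x)$ at the other sites. Thus a local maximum of the right parity drops by $2$ with probability $3/4$. We call the update of one site a \emph{gate}. If up-steps are read as particles, this is TASEP. Put $K_n(z,y)=\Phi_{n-1}\cdots\Phi_0\mathsf w_z(y)$. Since $\Phi_n$ commutes with maxima and with adding constants,
\begin{equation}\label{eq:var}
h_n(y)=\max_z\{h_0(z)+K_n(z,y)\}.
\end{equation}
For paths $h$ and $g$, the supremum of $\Phi_nh+g$ equals the supremum of $h+g$ over the sites where no drop is attempted. This is symmetric in $h$ and $g$, so
\begin{equation}\label{eq:backward}
K_n(\cdot,y)=\Phi_0\cdots\Phi_{n-1}\mathsf w_y .
\end{equation}
The maps $\Phi_n$ preserve the coordinatewise order of increments. Hence
\begin{equation}\label{eq:quad}
K_n(z+1,y)-K_n(z,y)\ \text{ is nondecreasing in }y .
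\end{equation}

Under $\mu_n^\lambda$, the increments are independent, and the odds of an up-step on edge $i$ are $e^\lambda/2$ if $i\equiv n\pmod 2$ and $2e^\lambda$ otherwise. We call $\lambda$ the \emph{tilt}. A gate turns two independent increments with odds $(2e^\lambda,e^\lambda/2)$ into independent increments with the odds exchanged. So $\Phi_n$ maps $\mu_n^\lambda$ to $\mu_{n+1}^\lambda$. Unless stated otherwise, $h_0\sim\mu_0^0$ and $h_0(0)=0$.

Given equal heights at its two neighbors, an updated site stays high, drops, or stays low with probabilities $1/5$, $3/5$, $1/5$. Therefore the stationary process has the following \emph{reversal property}: when time runs backward, $-h$ evolves by the same rule.

\begin{proposition}\label{prop:ref}
Suppose $y_N/N^2\to x$ and $n_N/N^3\to t>0$. Then $(3h_{n_N}(y_N)+n_N)/(2N)$ converges in distribution to $\hh(x,t)$, jointly for any finite number of such sequences. For each $p<\infty$,
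\begin{equation}\label{eq:moments}
\|h_n(y)-h_0(y)+n/3\|_{L^p}\le C_pn^{1/3}.
\end{equation}
\end{proposition}

This is a consequence of \cite{DV}. The details are in Section \ref{sec:exit}.

\subsection{The comparison theorem}
Consider states $(s,h,r)$, where $s\in\{0,1,2\}^\Z$, the path $h$ is tied to $s$ by \eqref{eq:height} with $\sigma_i=(-1)^i$, and $r\in(\F_2^6)^\Z$ lists the registers. Let $\Gamma$ perform step (ii) of Section \ref{sec:contrib} in all cells and then step (iii) in all cells. Heights are updated as described there, and $r$ is unchanged.

Suppose $(\sigma_{x-1},\sigma_x)=(-1,1)$. Then $x$ is a local maximum exactly when $s_{x-1},s_x\in\{0,1\}$. Inspection of the collision rule shows that \eqref{eq:height} holds again after a collision at $x$, with $\sigma_{x-1}$ and $\sigma_x$ exchanged. Thus $\Gamma$ is a bijection of the state space.

Let $(\Lambda_a)$ be a finite family of bijections of $(\F_2^6)^\Z$. The \emph{driven process} starts from uniform $(s,r)$ with $h(0)=0$. At step $k\ge0$ it applies $\Lambda_{a_k}$ to the registers and then $\Gamma$, where the $a_k$ are i.i.d.\ uniform.

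Fix $\theta\in\R$. Let $\Hh$ be the space of functions with $w(s,h+c,r)=e^{\ii\theta c}w(s,h,r)$ for $c\in\Z$ and $\|w\|^2=\E|w|^2<\infty$, where $(s,r)$ is uniform. Define
\[
Uw=w\circ\Gamma,\qquad Ww=\text{the average over $a$ of }w\circ\Lambda_a,\qquad \Pi w=\text{the average of $w$ over }r .
\]
The operator $U$ is unitary, and the driven process has transition operator $\Tt=WU$. Put $\Hh_0=\Pi\Hh$ and $P=\Pi U\Pi$.

When the register bits are independent of the spins, each of the three layers of flips in $\Gamma$ makes the spins in $\{0,1\}$ independent and uniform, given the path. Hence $Pw$ is obtained by averaging $w$ given the path and then applying the kernel of two TASEP steps. In particular, $Pw$ and $P^*w$ are functions of the path alone.

A \emph{test function} of horizon $T$ and strength $\vartheta$ is a TASEP expectation
\begin{equation}\label{eq:test}
f(h)=\E\Bigl[\exp\Bigl(\ii\sum_j\theta_jh_{n_j}(y_j)\Bigr)\Bigm|h_0=h\Bigr],\qquad 0\le n_j\le T,\quad\sum_j|\theta_j|\le\vartheta,
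\end{equation}
where the sum is finite. It belongs to $\Hh_0$ for $\theta=\sum_j\theta_j$. Let $e_\theta(h)=e^{\ii\theta h(0)}$.

\begin{theorem}\label{thm:compare}
Assume the following.
\begin{enumerate}[label={\rm(\arabic*)}]
\item {\rm(Locality)} Each $\Lambda_a$ and each $\Lambda_a^{-1}$ has finite range.
\item {\rm(Invariance)} Each $\Lambda_a$ preserves the uniform product measure.
\item {\rm(Spectral gap)} $\ve:=\|W-\Pi\|<1$.
\end{enumerate}
Then there are numbers $o_T\to0$ such that, for all $n\le T$ and all test functions of horizon $T$ and strength $\vartheta$,
\begin{equation}\label{eq:compare}
\|\Tt^nf-P^nf\|\le o_T\,\vartheta T^{1/3},\qquad|\langle e_\theta,\Tt^nf-P^nf\rangle|\le o_T\,\vartheta^2T^{2/3}.
\end{equation}
Consequently, if $h_{2k}$ denotes the height of the driven process after $k$ steps, then the convergence in Proposition \ref{prop:ref} holds for these heights, together with that of the first two moments.
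\end{theorem}

Say that $S$ has \emph{depth} $R\ge1$ if $S=A_1(1-\Pi)A_2$, where each $A_i$ is a product of at most $R$ factors from $\{U,W,\Pi\}$. The next proposition, proved in Section \ref{sec:key}, is the main estimate.

\begin{proposition}\label{prop:key}
For each $\kappa\in(0,1/100)$ there is $\gamma(\kappa)>0$ such that the following holds for all large $T$. Let $J=\lfloor T^\kappa\rfloor$, let $S$ have depth $R\le T^{\gamma(\kappa)}$, and let $f$ be as in \eqref{eq:test}. Then there are $q_m\in\ker\Pi$, $0\le m\le T$, with
\[
P^{J+1}\Pi SP^mf=\Pi Uq_m,\qquad\Bigl(\sum_m\|q_m\|^2\Bigr)^{1/2}\le\vartheta T^{1/3-\kappa/10}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Since $W\Pi=\Pi W=\Pi$, we have $\Tt=V+V'$ with $V=\Pi U$ and $V'=W(1-\Pi)U$. The range of $V'$ lies in $\ker\Pi$. To treat both claims in \eqref{eq:compare} together, put
\[
[u]=\|u\|+(\vartheta T^{1/3})^{-1}|\langle e_\theta,u\rangle| .
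\]
By \eqref{eq:moments} and the reversal property, for $n\le T$,
\begin{equation}\label{eq:loss}
\|f\|^2-\|P^nf\|^2\le C\vartheta^2T^{2/3},\qquad\|e_\theta\|^2-\|P^{*n}e_\theta\|^2\le C\vartheta^2T^{2/3}.
\end{equation}
Indeed, each left side is at most the mean conditional variance of an exponential of the form in \eqref{eq:test}.

\smallskip
\emph{Step 1: the energy identity.} Let $q_0,\dots,q_n\in\ker\Pi$ and $\|q\|^2=\sum_j\|q_j\|^2$. We claim that, for $l\ge0$,
\begin{equation}\label{eq:energy}
\Bigl[\sum_{j+m_0+\dots+m_l+l=n}V^{m_l}V'\cdots V^{m_1}V'V^{m_0}q_j\Bigr]\le C\ve^l\|q\| .
\end{equation}
Put $p_i=\sum_{j\le i}V^{i-j}q_j$. The sum $p_{i+1}=\Pi Up_i+q_{i+1}$ is orthogonal and $U$ is unitary, so
\[
\|p_n\|^2+\sum_{i<n}\|(1-\Pi)Up_i\|^2=\|q\|^2 .
\]
Also $\langle e_\theta,p_n\rangle=\sum_{j<n}\langle(1-\Pi)U^*P^{*(n-j-1)}e_\theta,q_j\rangle$. For $w\in\Hh_0$,
\begin{equation}\label{eq:defect}
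\|(1-\Pi)U^*w\|^2=\|w\|^2-\|P^*w\|^2,
\end{equation}
so the Cauchy-Schwarz inequality and \eqref{eq:loss} give \eqref{eq:energy} for $l=0$. The sequence $q'_{i+1}=V'p_i$, $q'_0=0$, lies in $\ker\Pi$ and has $\|q'\|\le\ve\|q\|$. Induction on $l$ proves the claim.

The bound \eqref{eq:energy} also holds, with $2C$, for the sum restricted to $m_0\ge1$. This is because the terms with $m_0=0$ equal $q_n$ if $l=0$, and otherwise form a sum of the same type with inputs $V'q_j$.

\smallskip
\emph{Step 2: the expansion.} We have $\Tt^nf-P^nf=\sum_{k\ge1}u_k$, where
\[
u_k=\sum_{m_0+\dots+m_k+k=n}V^{m_k}V'\cdots V^{m_1}V'P^{m_0}f .
\]
Apply \eqref{eq:energy} to $q_{m+1}=V'P^mf$. Here $\|q\|^2\le\ve^2(\|f\|^2-\|P^nf\|^2)$, so $[u_k]\le C\ve^k\vartheta T^{1/3}$. It remains to show that $[u_k]=o(\vartheta T^{1/3})$ for each fixed $k$, uniformly in $f$ and $n$.

Set $\kappa_k=1/200$ and $\kappa_{i-1}=\frac12\min\{\gamma(\kappa_i),\kappa_i/(20k)\}$. Let $J_i=\lfloor T^{\kappa_i}\rfloor$. For $i\ge1$, call $m_i$ \emph{long} if $m_i\ge J_i+2$.

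Consider the terms in which $m_i$ is the first long exponent, and fix $m_1,\dots,m_{i-1}$. For large $T$ there are at most $T^{\kappa_i/20}$ choices, and $S=UV'V^{m_{i-1}}\cdots V^{m_1}V'$ has depth at most $T^{\gamma(\kappa_i)}$. Proposition \ref{prop:key} gives
\[
V^{m_i}V'\cdots V^{m_1}V'P^{m_0}f=V^{m_i-J_i-2}P^{J_i+1}\Pi SP^{m_0}f=V^{m_i-J_i-1}q_{m_0}.
\]
Sum over $m_0,m_i,\dots,m_k$ with the restricted form of \eqref{eq:energy}. These terms contribute at most $C\vartheta T^{1/3-\kappa_i/20}$ to $[u_k]$.

There are at most $T^{2\kappa_k}$ terms with no long exponent. Put $v=P^{m_0}f$. Since $\Gamma$ changes each height by at most $2$, such a term has norm at most $\|(1-\Pi)Uv\|\le\|Uv-v\|\le2\vartheta$. It has the form $Sv$ with $S$ of depth $R\le C_kT^{\kappa_k}$. By Lemma \ref{lem:local} below, its inner product with $e_\theta$ is at most $CR^3\vartheta^2$. So these terms also contribute $o(\vartheta T^{1/3})$, and \eqref{eq:compare} follows.

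\smallskip
\emph{Step 3: the limit.} Take $T$ of order $N^3$ and $\vartheta$ of order $N^{-1}$. A joint characteristic function of the rescaled heights is the mean of
\[
\overline{e_\theta}\;\Tt^{n_1}\bigl(\chi_1\Tt^{n_2}(\chi_2\cdots\Tt^{n_p}\chi_p)\bigr),
\]
where each $\chi_i$ is the exponential of an imaginary linear combination of heights. Replace $\Tt$ by $P$ in one factor at a time, starting with the innermost. Each replacement is applied to a test function, so it costs $o(1)$ by \eqref{eq:compare}. This gives the convergence in distribution.

Now take $f=e^{\ii\theta h(y)}$ in the second bound of \eqref{eq:compare}, and let $\theta\to0$ with $T$ fixed. The bounded variable $h_{2n}(y)-h_0(0)$ has the same mean in both processes, and its second moments differ by at most $2o_TT^{2/3}$. The TASEP moments converge by Proposition \ref{prop:ref}.
\end{proof}

\section{The KPZ limit of the automaton}\label{sec:automaton}

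Let $\Lambda_0,\dots,\Lambda_3$ apply step (i) of Section \ref{sec:contrib} in all cells at once. They are linear involutions of finite range, so hypotheses (1) and (2) of Theorem \ref{thm:compare} hold.

\begin{lemma}\label{lem:gap}
These maps satisfy $\|W-\Pi\|<1$.
\end{lemma}

\begin{proof}
The mean-zero functions of the registers have the orthonormal basis $(-1)^{\sum_j(u_j\cdot b_j+v_j\cdot c_j)}$, where $u,v:\Z\to\F_2^3$ have finite support and are not both zero. Composition with $\Lambda_1,\Lambda_2,\Lambda_3$ permutes this basis, sending $(u,v)$ to
\[
(v,u),\qquad(u,v+u),\qquad(u,v+u_{\cdot+1}).
\]
Let $d(u)$ be the leftmost point of the support of $u$, with $d(0)=\infty$. Split the basis into $A_<,A_=,A_>$ according to the order of $d(u)$ and $d(v)$. The three permutations map
\[
A_>\text{ into }A_<,\qquad A_<\text{ into }A_=,\qquad A_<\cup A_=\text{ into }A_>,
\]
respectively.

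Suppose that mean-zero unit vectors $w_n$ satisfy $\|Ww_n\|\to1$. Since $\Lambda_0$ is the identity, $\|w_n\circ\Lambda_a-w_n\|\to0$ for each $a$. Along a subsequence, the squared norms of $w_n$ on the three sets converge to $p_<,p_=,p_>$, with sum one. The inclusions give $p_>\le p_<\le p_=$ and $p_<+p_=\le p_>$. So all three vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X_k$ be the configuration in which each cell $j$ is recorded at time $j+2k$, when token $k$ reaches it. Given the tokens, any finite part of $X_k$ is obtained from the initial cells by finitely many permutations $(\Gamma_j^a)^{\pm1}$. So $X_k$ is uniform and independent of the tokens.

Token $k$ turns $X_k$ into $X_{k+1}$ by applying the maps $\Gamma_j^{a_k}$ in increasing order of $j$. This is the same as performing all steps (i), then all steps (ii), and then all steps (iii), because the operations whose order is changed commute. Thus $(X_k)$ is the driven process. Only $\Gamma_j^a$ makes collisions at $2j-1$ and $2j$, so the heights are related by
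\[
H(x,n)=h_{2k}(x),\qquad k=\Bigl\lceil\frac{n-\lceil x/2\rceil}{2}\Bigr\rceil,\qquad 2k=n-\frac x2+O(1).
\]
Theorem \ref{thm:compare} and Lemma \ref{lem:gap} now give the claims on $H^N$ for $t>0$. To include $t=0$ in the joint law, start the driven process at $k=-\lfloor N^3/2\rfloor$, and use that $\hh(\cdot,1+\cdot)-\hh(0,1)$ has the law of $\hh$ \cite{MQR}. The moments at $t=0$ are those of a random walk.

Finally, let $F_n(x)=\Var H(x,n)$. The increments of $H$ are stationary under shifts by $4\Z\times2\Z$, so the covariance in \eqref{eq:twopoint} equals $\frac12[F_n(x+4)+F_n(x-4)-2F_n(x)]$. Theorem \ref{thm:compare} allows arbitrary convergent sequences of points, so $n^{-2/3}F_n(\lfloor xn^{2/3}\rfloor)\to\frac49\mathsf g(x)$ locally uniformly. After summation by parts, the left side of \eqref{eq:twopoint} converges to $\frac89\int\varphi''\mathsf g=\frac{32}9\int\varphi f_{\rm KPZ}$.
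\end{proof}

\section{Details of the exit point and gradient bounds}\label{sec:details}

Throughout this section, $h_n$ denotes TASEP. By a shift of one site, all statements also apply when the first update is on the odd sites.

\subsection{Exit points}\label{sec:exit}
Put $m_\pm(\lambda)=\tanh\frac{\lambda\pm\log2}2$, $\mathsf u=\frac12(m_++m_-)$ and $\mathsf v=\frac12(m_--m_+)$. These are the slope and the velocity under tilt $\lambda$. We have $\mathsf u(0)=0$ and $\mathsf v(0)=-1/3$, and $\psi:=\mathsf v'/\mathsf u'$ satisfies $\psi(\lambda)=\lambda/3+O(\lambda^3)$. For fixed $(y,n)$, let $2M(\lambda)$ be the mean of $h_n(y)$ under tilt $\lambda$. Then
\begin{equation}\label{eq:M}
2M(\lambda)=y\mathsf u(\lambda)+n\mathsf v(\lambda)+O(1),\qquad2M'(\lambda)=\mathsf u'(\lambda)\bigl(y+n\psi(\lambda)\bigr)+O(1).
\end{equation}

Let $h_0^{a,b}$ vanish at $0$ and have tilt $a$ on the left of $0$ and tilt $b$ on the right. Couple these paths so that increments increase with the tilt. The analogue of the identity of \cite{Rains,EJS} is
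\begin{equation}\label{eq:EJS}
\E\exp\bigl(\tfrac{a-b}2\,h_n^{a,b}(y)\bigr)=\exp\int_b^aM(\lambda)\,d\lambda .
\end{equation}
To prove it, take $L\ge\max(0,y+n)$ and write $h_n(y)=h_0(L)-D$. The factor $e^{(a-b)h_0(L)/2}$ changes the tilt on $[0,L]$ from $b$ to $a$, with normalization $\exp\int_b^a\frac12\E^\lambda h_0(L)\,d\lambda$. Under a constant tilt, apply only the gates on which $h_n(y)$ depends. The resulting path has independent increments with that tilt, and $D$ is its increment from $y$ to $L$. So $\E^ae^{(b-a)D/2}=\exp\int_a^b\frac12\E^\lambda D\,d\lambda$, and \eqref{eq:EJS} follows.

\begin{lemma}\label{lem:exit}
There is $\lambda_0>0$ with the following property. Let $h\sim\mu_0^\lambda$ with $|\lambda|\le\lambda_0$, and let $0\le r\le\lambda_0n$ and $R\ge0$. The probability that $h+K_n(\cdot,y)$ has an $R$-maximizer at distance more than $r$ from $y+n\psi(\lambda)$ is at most $Ce^{R-cr^3/n^2}$.
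\end{lemma}

\begin{proof}
By reflection it suffices to consider $R$-maximizers on the right. We may assume that $r$ is large. After an even shift, $y+n\psi(\lambda)+r\in[0,2]$. Put $\alpha=c_1r/n$ with $c_1$ small. By \eqref{eq:M}, $M'\le-cr$ on $[\lambda,\lambda+2\alpha]$.

If there is an $R$-maximizer in $[0,\infty)$, this remains so when the tilt on the right is increased. Hence
\[
h_n^{\lambda,\lambda+\alpha}(y)\le R+\max_{z\ge0}\{h_0^{\lambda,\lambda+\alpha}(z)+K_n(z,y)\}\le R+h_n^{\lambda+2\alpha,\lambda+\alpha}(y).
\]
By the Cauchy-Schwarz inequality and \eqref{eq:EJS}, this has probability at most
\[
e^{\alpha R/4}\,\E\exp\Bigl(\tfrac\alpha4\bigl(h_n^{\lambda+2\alpha,\lambda+\alpha}(y)-h_n^{\lambda,\lambda+\alpha}(y)\bigr)\Bigr)
\le\exp\Bigl(R+\tfrac12\int_{\lambda+\alpha}^{\lambda+2\alpha}M-\tfrac12\int_\lambda^{\lambda+\alpha}M\Bigr)\le e^{R-cr\alpha^2}.\qedhere
\]
\end{proof}

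\begin{proof}[Proof of Proposition \ref{prop:ref}]
We start with \eqref{eq:moments}. Let $r=\xi n^{2/3}\le\lambda_0n$ with $\xi\ge1$. Shift so that $y\in[-r-2,-r]$, and put $\alpha=c_1r/n$. By Lemma \ref{lem:exit}, outside an event of probability $Ce^{-c\xi^3}$, all maximizers for tilt $\alpha$ are negative. In that case $h_n^{0,\pm\alpha}(y)=h_n^{0,0}(y)$.

On $[-\alpha,\alpha]$ we have $|M-M(0)|\le Cr\alpha$. So \eqref{eq:EJS} and Markov's inequality give
\[
\Pp\bigl(|h_n(y)+n/3|>C\xi^2n^{1/3}\bigr)\le Ce^{-c\xi^3}.
\]
Hoeffding's inequality gives the same bound for $|h_0(y)|$. Since $|h_n(y)-h_0(y)|\le2n$ always, \eqref{eq:moments} follows.

By \eqref{eq:var} and Lemma \ref{lem:exit}, we may replace $h_0$ by $\max_{|z|\le LN^2}(h_0(z)+\mathsf w_z)$. The error in probability is small for large $L$, uniformly in large $N$. We then realize the same Markov chain in a different way. The drop of site $x$ from level $\ell$ becomes possible once the sites $x\pm1$ have dropped from level $\ell+1$. It occurs $1+2Y_{x,\ell}$ steps later, where the $Y_{x,\ell}$ are i.i.d.\ with $\Pp(Y_{x,\ell}=k)=\frac34 4^{-k}$ for $k\ge0$.

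Use coordinates $p=(i,j)$ with $i-j=x$ and $i+j=-\ell$, and let $G$ be the last-passage time of the weights $Y$. For a wedge with tip $p$, the drop $q$ occurs at time $2G(p,q)+|q-p|_1+O(1)$. A maximum of wedges evolves as the maximum of their evolutions.

The theorem of Dauvergne and Vir\'ag \cite{DV} for geometric weights of mean $1/3$ provides a coupling in which
\[
G(p,q)=|q-p|_1+N\Ll(x',t';x,t)+o(N)
\]
locally uniformly in $(x',t';x,t)$ with $t'<t$. Here $(i-j,3(i+j))$ equals $(x'N^2,t'N^3)$ at $p$ and $(xN^2,tN^3)$ at $q$. So, for the wedge $h_0(z)+\mathsf w_z$, the height $\ell$ at $(y_N,n_N)$ satisfies
\[
3\ell+n_N=3h_0(z)+2N\Ll(z/N^2,0;x,t)+o(N),
\]
uniformly in $|z|\le LN^2$, in probability. The increments of $h_0$ have variance $8/9$, so $3h_0(N^2\,\cdot)/(2N)$ converges to $B$. Maximize over $z$ and let $L\to\infty$.
\end{proof}

\subsection{The two-type invariant measure}
The next lemma is the queueing construction of \cite{DJLS,FM}. Discrete-time versions appear in \cite{MS}. We include the short verification.

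\begin{lemma}\label{lem:twotype}
For $\lambda>0$ there are couplings $\nu_n$ of $g^-\sim\mu_n^{-\lambda}$ and $g^+\sim\mu_n^{\lambda}$, depending only on the parity of $n$, with two properties. Applying $\Phi_n$ to both paths maps $\nu_n$ to $\nu_{n+1}$. For each $x$, the increments of $g^+$ on the left of $x$ are independent of the increments of $g^-$ on the right of $x$.
\end{lemma}

\begin{proof}
Run a stationary queue from right to left. Services are the up-steps of $g^+$. Arrivals are the up-steps of an independent sample of $\mu_n^{-\lambda}$, and an arrival may be served at once. Let the up-steps of $g^-$ be the used services. The independence is then clear.

If an edge has arrival and service probabilities $\alpha$ and $\beta$, then $\alpha(1-\beta)/(\beta(1-\alpha))=e^{-2\lambda}$. So the queue length has law $\pi(k)\propto e^{-2\lambda k}$ everywhere. The probability that a service is used and leaves $k$ customers is $\beta[\alpha\pi(k)+(1-\alpha)\pi(k+1)]=\alpha\pi(k)$. By induction along the edges, $g^-\sim\mu_n^{-\lambda}$.

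Give an edge type $1$, $2$ or $0$ if it has a used service, an unused service or no service. A gate exchanges the pairs $10$, $12$ and $20$ with probability $3/4$. An edge with odds $ae^{\pm\lambda}$ has weight matrices
\[
X_1(a)=a(D+a),\qquad X_2(a)=aO,\qquad X_0(a)=1+aE,
\]
with rows and columns indexed by the queue lengths on its left and right. Here $E$ adds a customer, $D$ removes one, and $O$ projects on the empty queue, so that $DE=1$ and $DO=OE=0$. We have omitted the normalization and the powers of $e^\lambda$. For a pair of edges, these are determined by the two outer queue lengths and the unordered pair of types. Now
\[
X_1(a)X_0(b)=a(D+a+b+abE),\qquad X_1(a)X_2(b)=a^2bO,\qquad X_2(a)X_0(b)=aO .
\]
Each of these is multiplied by $b/a$ when $a$ and $b$ are exchanged. Direct multiplication also shows that $X_i(a)X_j(b)+X_j(a)X_i(b)$ is symmetric in $(a,b)$ for all $i,j$. For $(a,b)=(2,1/2)$, we have $b/a=1/4$. So a gate has the same effect on the weights as exchanging $a$ and $b$.
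\end{proof}

We can now bound the probability that one point is a near-maximizer for both $h$ and $-h$.

\begin{lemma}\label{lem:maxmin}
Fix $\kappa>0$ and $\delta\in(0,1/10)$, and let $T^\kappa\le n\le n'\le3T$ and $R\ge1$. Let $h\sim\mu_0^0$. Let $K^1,K^2$ be kernels of $n'$ steps and $K^3$ a kernel of $n$ steps, with all four objects independent. Suppose $|x-y'|\le2(n')^{2/3+\delta}$ and $|x-y|\le2n^{2/3+\delta}$. For large $T$, the probability that $x$ is an $R$-maximizer of each of
\[
h+K^1(\cdot,y'),\qquad h+K^2(\cdot,y'),\qquad-h+K^3(\cdot,y)
\]
is at most $T^{C\delta}R^6/(nn')$.
\end{lemma}

\begin{proof}
Put $\lambda=n^{-1/3+2\delta}$ and $\ell=\lambda^{-2}$. By \eqref{eq:backward}, $K^3(\cdot,y)$ is a TASEP evolution of $\mathsf w_y$. Evolve an independent pair $(\tilde g^-,\tilde g^+)$ from Lemma \ref{lem:twotype} by the same maps. This gives
\[
g_3^\pm(z)=\max_u\{K^3(z,u)+\tilde g^\pm(u)\}.
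\]
By Lemma \ref{lem:exit}, outside a negligible event, the maximizers are to the right of $y$ for $g_3^+$ and to the left of $y$ for $g_3^-$, for all $|z-x|\le\ell+1$. Then \eqref{eq:quad} gives, for $|z-x|\le\ell$,
\[
g_3^-(z+1)-g_3^-(z)\le K^3(z+1,y)-K^3(z,y)\le g_3^+(z+1)-g_3^+(z).
\]
Construct $g_1^\pm$, $g_2^\pm$ and $\ell'$ in the same way from $n'$. Normalize all paths to vanish at $x$. Outside the negligible events, the event in the lemma implies
\[
h+g_1^-\le R\ \text{ and }\ h+g_2^-\le R\ \text{ on }[x,x+\ell'],\qquad g_3^--h\le R\ \text{ on }[x,x+\ell],
\]
and the same inequalities for the $g_i^+$ on the left of $x$. The two sides are independent by Lemma \ref{lem:twotype}. By Lemma \ref{lem:persist}, each has probability at most $T^\delta R^3(\ell\ell')^{-3/4}$. Finally, $(\ell\ell')^{-3/2}=(nn')^{-1+6\delta}$.
\end{proof}

\subsection{Gradients of the TASEP semigroup}
For $w\in\Hh_0$ that depends only on the path, put $\Dd(w)=\sum_x\E|\nabla_xw|^2$.

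\begin{lemma}\label{lem:dirichlet}
For $w\in\Hh_0$, we have $\Dd(Pw)\le C(\|w\|^2-\|Pw\|^2)$. The same holds for $P^*$.
\end{lemma}

\begin{proof}
We may assume that $w$ depends only on the path. Write $P=Q_0Q_1$, where $Q_0$ and $Q_1$ are the kernels of the even and odd steps. Norms and expectations are taken in the stationary law at the appropriate time.

Condition on the odd heights. The even sites with equal neighbors carry independent two-valued variables. The kernel $Q_0$ acts on each of them separately, and the correlation between the values before and after is $1/4$. Expand $v=\sum_Av_A$ in the orthogonal product basis, indexed by finite sets $A$ of such sites. Then $Q_0$ multiplies the norm of $v_A$ by $4^{-|A|}$. So
\begin{equation}\label{eq:even}
\sum_{z\text{ even}}\E|\nabla_zQ_0v|^2\le C\sum_A|A|16^{-|A|}\|v_A\|^2\le C(\|v\|^2-\|Q_0v\|^2).
\end{equation}
This remains true, with a larger $C$, if two gates are omitted from $Q_0$ in each term on the left.

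For odd $x$, let $Q'$ omit the gates at $x\pm1$. Paths that agree off $\{x-1,x,x+1\}$ are connected by single-site moves at these sites, and have comparable weights. Hence $\E|\nabla_xQ_0v|^2\le C\sum_{|z-x|\le1}\E|\nabla_zQ'v|^2$. Moreover, $\nabla_xQ'v=Q'\nabla_xv$. Therefore
\[
\Dd(Q_0v)\le C(\|v\|^2-\|Q_0v\|^2)+C\sum_{x\text{ odd}}\E|\nabla_xv|^2 .
\]
Take $v=Q_1w$ and use the analogue of \eqref{eq:even} for $Q_1$. The reversal property gives the claim for $P^*$.
\end{proof}

The next lemma says that, after $n$ steps, the gradient of an arbitrary function is carried by likely exit points.

\begin{lemma}\label{lem:smooth}
Fix $\delta\in(0,1/10)$. Let $n$ be large and let $Q$ be the kernel of $n$ TASEP steps. There are functions $0\le\zeta_x\le n^7$ with $\E\zeta_x\le\exp(-n^{\delta/2})$ such that
\[
Y_x(h)=\sum_{|y-x|\le n^{2/3+\delta}}\Pp\bigl(x\text{ maximizes }h+K_n(\cdot,y)\bigm|h\bigr)+\zeta_x(h)
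\]
has the following property. For every $w$ with $\Dd(w)<\infty$, there are functions $A_x\ge0$ with
\[
|\nabla_xQw|^2\le Y_xA_x\ \text{ whenever $x$ is a local minimum},\qquad\sum_x\E A_x\le n^{5\delta}\Dd(w).
\]
\end{lemma}

\begin{proof}
Let $x$ be a local minimum of $h$. Evolve $h$ and $h^x$ with the same noise, to $h_n$ and $h_n^{(x)}$. By \eqref{eq:var}, $h_n^{(x)}=h_n+2\cdot\ind_{I_x}$, where $I_x$ is the set of $y$ such that $x$ maximizes $h+K_n(\cdot,y)$. By \eqref{eq:quad}, $I_x$ is an interval, and it lies in $[x-n,x+n]$. Put $\Delta_x=w(h_n^{(x)})-w(h_n)$, so that $\nabla_xQw(h)=\E[\Delta_x\mid h]$. If $x$ is not a local minimum, put $I_x=\varnothing$ and $\Delta_x=0$.

Let $\rho=n^\delta$, and let $\Gg_x$ be the event on which
\begin{enumerate}[label=(\alph*)]
\item every $y\in I_x$ satisfies $|y-x|\le n^{2/3+\delta}$;
\item all runs of $h_n$ in $[x-2n,x+2n]$ have length at most $\rho$;
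\item every $y\in[x-n,x+n]$ lies in at most $\rho$ of the intervals $I_z$.
\end{enumerate}
We claim that $\Pp(\Gg_x^c)\le Cne^{-c\rho}$. For (a), use Lemma \ref{lem:exit}, and for (b), use stationarity. For (c), fix $y$, and condition on $K_n$ and on the heights of one parity. The remaining sites with equal neighbors are independently high or low, each with probability at least $1/5$. Among those in $[y-n,y+n]$, let $\mathcal M$ be the set where the low value of $h+K_n(\cdot,y)$ is largest. If $y\in I_z$ for a site $z$ of this parity, then $z\in\mathcal M$ and every site of $\mathcal M$ is low. So $k$ or more such sites $z$ occur with probability at most $(4/5)^k$. This proves the claim.

Set $\zeta_x=n^7\Pp(\Gg_x^c\mid h)$ and, with $0/0=0$,
\[
A_x=2\,\E\Bigl[\frac{|\Delta_x|^2}{|I_x|}\ind_{\Gg_x}\Bigm|h\Bigr]+2n^{-7}\,\E\bigl[|\Delta_x|^2\bigm|h\bigr].
\]
Since $\E[|I_x|\ind_{\Gg_x}\mid h]+\zeta_x\le Y_x$, the pointwise bound follows from the Cauchy-Schwarz inequality.

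If $I_x\neq\varnothing$, then $h_n^{(x)}=h_n^{a,b}$, where $a$ and $b$ are the edges that bound $I_x$. Summing Lemma \ref{lem:move} over all possible $a,b$, with no restriction on runs, gives $\sum_x\E|\Delta_x|^2\le Cn^7\Dd(w)$. This handles the second term of $A_x$.

For the first term, let $\mathcal M_m$ be the function in Lemma \ref{lem:move}, with range $2n+1$ and run length $3\rho+2$. Take any $m\in I_x$. The exchange of edges $a$ and $b$ can be made as two exchanges with edge $m$, in an order that depends on the increment at $m$. So the intermediate path differs from each of $h_n$ and $h_n^{(x)}$ by at most one exchange of edge $m$ with an edge within distance $|I_x|$. On $\Gg_x$ this gives
\[
\frac{|\Delta_x|^2}{|I_x|}=\sum_{m\in I_x}\frac{|\Delta_x|^2}{|I_x|^2}\le2\sum_{m\in I_x}\bigl(\mathcal M_m(h_n)+\mathcal M_m(h_n^{(x)})\bigr).
\]
Sum over $x$ and take expectations. By (c), each $\mathcal M_m(h_n)$ is counted at most $\rho$ times. In the terms with $h_n^{(x)}$, change variables from $h$ to $h^x$, which costs a bounded factor. The condition $m\in I_x$ then says that lowering the new initial path at $x$ lowers its evolution at $m$. By \eqref{eq:var}, this holds for at most one $x$. The total is therefore at most $C\rho\sum_m\E\mathcal M_m\le C\rho^4(\log n)\Dd(w)$.
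\end{proof}

\subsection{Proof of the main estimate}\label{sec:key}
For a depth $R$ and $x\in2\Z$, let $B_x=[x-C_0R,x+C_0R]$. Here $C_0$ is a large constant that depends on the ranges of the $\Lambda_a^{\pm1}$. Let $\E_x$ and $\Var_x$ be the conditional expectation and variance given the heights outside $B_x$. For a function $v$ of the path, define
\[
\osc_xv(h)=\sup\bigl\{|v(h')-v(h'')|:\ h'=h''\text{ and }|h'-h|\le C_0R\text{ outside }B_x\bigr\}.
\]
This depends only on the heights outside $B_x$.

\begin{lemma}\label{lem:local}
Let $S$ have depth $R$. Let $v,w\in\Hh_0$ be functions of the path, with $v$ depending on finitely many heights. Then
\[
|\langle w,Sv\rangle|\le\sum_{x\in2\Z}\E\bigl[|w-\E_xw|\,\osc_xv\bigr].
\]
In particular, $|\langle e_\theta,Sv\rangle|\le CR^3\vartheta^2$ if $v$ is a test function of strength $\vartheta$.
\end{lemma}

\begin{proof}
Fix the value of $a$ in each factor $W$. Realize each $\Pi$ by swapping the registers with an independent spare copy, which we include in the state $X$. Then $\langle w,Sv\rangle=\E[\overline w\,(v(h')-v(h''))]$, where $h'$ and $h''$ are the final heights under two compositions of local bijections. The two compositions differ only in one layer of swaps, which is present in the second and absent from the first.

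Let $v_x(X)$ be the value of $v$ at the final height when that layer is performed only in the cells $j<x/2$. The difference telescopes into the finite sum $\sum_x(v_x-v_{x+2})$. Let $\Psi$ be the part of the composition that precedes the layer, and let $\tau$ be the swap in cell $x/2$. Then
\[
v_{x+2}=v_x\circ\pi_x,\qquad\pi_x=\Psi^{-1}\circ\tau\circ\Psi .
\]
The bijection $\pi_x$ preserves the measure, and by locality it changes no height outside $B_x$. So $\E_xw$ is invariant under $\pi_x$, and $\E[\overline{\E_xw}\,(v_x-v_{x+2})]=0$. By locality again, $|v_x-v_{x+2}|\le\osc_xv$. This proves the first bound.

For $w=e_\theta$, only $CR$ terms are nonzero, and in each of them both factors are at most $CR\vartheta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We choose $\delta$ small in terms of $\kappa$, and then $\gamma=\gamma(\kappa)=\kappa\delta/4$. Put $n=2J$ and $v=P^mf$. Let $w\in\Hh_0$, $w_1=P^*w$ and $w_2=P^{*J}w_1$, so that $\langle w,P^{J+1}\Pi Sv\rangle=\langle w_2,Sv\rangle$.

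\smallskip
\emph{The forward factor.} The function $v$ has the form \eqref{eq:test}, with times $n_j'=n_j+2m\le3T$. Evolve two paths from the definition of $\osc_xv$ with the same noise. Their heights at $(y_j,n_j')$ differ by at most $CR$. They differ only if $|x-y_j|\le n_j'+CR$ and one of the two paths has a maximizer in $B_x$. Hence
\[
\osc_xv\le CR\sum_j|\theta_j|Z_{x,j},\qquad Z_{x,j}=\ind\{|x-y_j|\le n_j'+CR\}\,\Pp\bigl(x\text{ is a $CR$-maximizer of }h+K_{n_j'}(\cdot,y_j)\bigm|h\bigr).
\]

\emph{The backward factor.} By the reversal property, Lemma \ref{lem:smooth} applies to $w_2$ with $-h$ in place of $h$. Let $\overline Y_x$ be the maximum of $Y_z(-h')$ over $z\in B_x$ and over paths $h'$ that agree with $h$ outside $B_x$. Then
\begin{equation}\label{eq:Ybar}
\overline Y_x\le\sum_{|y-x|\le2n^{2/3+\delta}}\Pp\bigl(x\text{ is a $CR$-maximizer of }-h+K_n(\cdot,y)\bigm|h\bigr)+\overline\zeta_x,
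\end{equation}
where $\E\overline\zeta_x\le C^R\exp(-n^{\delta/2})$ is negligible. Lemmas \ref{lem:poincare} and \ref{lem:smooth} give $\Var_xw_2\le CR^C\,\overline Y_x\sum_{z\in B_x}\E_xA_z$. Here the local maxima are accounted for by the change of variables $h\mapsto h^z$.

Insert both bounds in Lemma \ref{lem:local} and apply the Cauchy-Schwarz inequality:
\begin{equation}\label{eq:pair}
|\langle w_2,Sv\rangle|\le C\vartheta R^Cn^{3\delta}\,\Dd(w_1)^{1/2}\max_j\Sigma_j^{1/2},\qquad\Sigma_j=\sum_x\E\bigl[Z_{x,j}^2\overline Y_x\bigr].
\end{equation}

\emph{The overlap.} Suppose $n_j'\ge n$. By Lemma \ref{lem:exit}, the terms of $\Sigma_j$ with $|x-y_j|>(n_j')^{2/3+\delta}$ are negligible. In the other terms, use \eqref{eq:Ybar}. A product of three conditional probabilities given $h$ is the conditional probability of the three events under independent noises, so Lemma \ref{lem:maxmin} applies. Summing over $x$ and $y$,
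\[
\Sigma_j\le T^{C\delta}R^6\,\frac{(n_j')^{2/3}n^{2/3}}{n_j'\,n}=T^{C\delta}R^6(n\,n_j')^{-1/3}.
\]
If $n_j'<n$, then $m<J$, and counting terms gives $\Sigma_j\le CJ^2$.

By Lemma \ref{lem:dirichlet} and \eqref{eq:defect}, $\Dd(w_1)\le C\|(1-\Pi)U^*w\|^2$. Since $R\le T^\delta$, the bound \eqref{eq:pair} becomes
\[
|\langle w,P^{J+1}\Pi SP^mf\rangle|\le\eta_m\|(1-\Pi)U^*w\|,\qquad\eta_m^2=\vartheta^2T^{C\delta}\bigl(J^{-1/3}(m+1)^{-1/3}+J^2\ind\{m<J\}\bigr).
\]
This holds for all $w\in\Hh_0$. The Riesz representation theorem gives $q_m\in\ker\Pi$ with $\|q_m\|\le\eta_m$ and $P^{J+1}\Pi SP^mf=\Pi Uq_m$. Finally,
\[
\sum_{m\le T}\eta_m^2\le\vartheta^2T^{C\delta}\bigl(T^{2/3-\kappa/3}+T^{3\kappa}\bigr)\le\vartheta^2T^{2/3-\kappa/5}
\]
if $\delta$ is small enough and $T$ is large.
\end{proof}

\appendix
\section{Estimates for random walks}

\begin{lemma}\label{lem:persist}
Let $1\le\ell\le\ell'\le3T$ and $R\ge1$. Let $g_0,\dots,g_3$ be independent paths that vanish at $0$, where $g_i$ has law $\mu_0^{\lambda_i}$ or $\mu_1^{\lambda_i}$. Assume $\lambda_0=0$ and $\lambda_1^2\ell',\lambda_2^2\ell',\lambda_3^2\ell\le1$. For each $\delta>0$ and all large $T$,
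\[
\Pp\bigl(g_0+g_1\le R\text{ and }g_0+g_2\le R\text{ on }[0,\ell'],\ \ g_3-g_0\le R\text{ on }[0,\ell]\bigr)\le T^\delta R^3(\ell\ell')^{-3/4}.
\]
\end{lemma}

\begin{proof}
On the relevant intervals, the density of the tilted law with respect to the untilted law is bounded in every $L^p$. By H\"older's inequality, it suffices to prove the bound for zero tilts, with a power of $\log T$ in place of $T^\delta$.

Sums of two consecutive increments are then i.i.d., bounded and centered, with the same law for all four paths. By the strong approximation of \cite{KMT}, outside a negligible event, the paths stay within $\log^2T$ of i.i.d.\ Brownian motions $B_0,\dots,B_3$ on $[0,\ell']$. Put $R'=R+2\log^2T$.

A planar Brownian motion started at distance $r$ from the apex of a wedge of angle $\alpha$ stays in it until time $t$ with probability at most $C(r/\sqrt t)^{\pi/\alpha}$ \cite{Spitzer}. The processes $B_0+B_1$ and $B_3-B_0$ have correlation $-1/2$, which corresponds to $\alpha=\pi/3$. So both stay below $R'$ on $[0,\ell]$ with probability at most $C(R'/\sqrt\ell)^3$.

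Outside a negligible event, $|B_i(\ell)|\le\sqrt\ell\log T$ for all $i$. The processes $B_0+B_1$ and $B_0+B_2$ have correlation $1/2$, which corresponds to $\alpha=2\pi/3$. So, given the past, both stay below $R'$ on $[\ell,\ell']$ with probability at most $C((R'+\sqrt\ell\log T)/\sqrt{\ell'})^{3/2}$. If $R'\le\sqrt\ell$, multiply the two bounds. Otherwise the second bound alone suffices.
\end{proof}

In the last two lemmas, $h$ has law $\mu_0^0$ or $\mu_1^0$, and $w$ is a function of the path with $w(h+c)=e^{\ii\theta c}w(h)$.

\begin{lemma}\label{lem:move}
Given a range $r\ge1$ and a run length $\rho\ge1$, let $\mathcal M_m(h)$ be the maximum of $|w(h^{m,e})-w(h)|^2/|e-m|^2$ over edges $e$ such that $0<|e-m|\le r$ and $h$ has no run longer than $\rho$ between $m$ and $e$. Then
\[
\E\mathcal M_m\le C\rho^3\sum_{|z-m|\le r}\frac{\E|\nabla_zw|^2}{1+|z-m|}.
\]
The same holds conditionally on the heights outside an interval, if only exchanges and sites $z$ inside the interval are included.
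\end{lemma}

\begin{proof}
By symmetry, let $e>m$, with an up-step at $m$ and a down-step at $e$. Let $e_1<\dots<e_k=e$ be the down-steps in $(m,e]$, and put $e_0=m$. Pass from $h^{m,e_i}$ to $h^{m,e_{i+1}}$ by moving the down-step at $e_{i+1}$ leftward to $e_i$, one edge at a time.

In total this takes $e-m$ single-site moves, one at each $z\in(m,e]$. The path $h'$ just before the move at $z$ has the increments of $h$, except possibly at $m$ and at three edges within distance $\rho+2$ of $z$. By the Cauchy-Schwarz inequality,
\[
\mathcal M_m(h)\le C\sum_{|z-m|\le r}\frac1{1+|z-m|}\sum_{h'}|\nabla_zw(h')|^2,
\]
where $h'$ runs over at most $C\rho^3$ such patterns of changes. Each pattern is an injective map that alters the weight of a path by a bounded factor. The patterns that occur do not change any height outside the interval between $m$ and $e$. Take expectations.
\end{proof}

\begin{lemma}\label{lem:poincare}
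Let $I$ be an interval of $L$ sites. Conditionally on the heights outside $I$,
\[
\Var w\le CL^C\sum_{z\in I}\E|\nabla_zw|^2.
\]
\end{lemma}

\begin{proof}
The increments are independent two-valued variables, with probabilities in $[1/3,2/3]$, conditioned on their sum. For such measures, Caputo \cite{Caputo} proved that $\Var w\le CL^{-1}\sum_{a,b}\E|w(h^{a,b})-w(h)|^2$, uniformly in the value of the sum. Bound each term by Lemma \ref{lem:move} with $r=\rho=L+1$.
\end{proof}

\end{document}
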